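\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{Infinitely many non-contractible closed geodesics on real projective spaces and spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
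We show that a time shift by a fraction of the period, combined with time reversal, forces a parity relation between the Betti numbers of sublevel sets of the energy. We use it to prove that every Riemannian metric on $\RP^n$, $n\ge4$, has infinitely many geometrically distinct non-contractible closed geodesics, and that the reciprocals of their lengths have divergent sum. The same holds on every topological spherical space form of dimension at least four, in each nontrivial free homotopy class that equals its inverse. No nondegeneracy or curvature assumption is made.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}
We first study how time shifts and time reversal act on the sublevel sets of the energy functional. The outcome is a monotonicity inequality and a parity theorem for their cohomology. We then combine these with a filling estimate for path spaces, and obtain infinitely many closed geodesics in a prescribed free homotopy class.

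\subsection{Closed geodesics in a prescribed homotopy class}
On a closed Riemannian manifold, minimizing the length gives one closed geodesic in each nontrivial free homotopy class. If the class has finite order, then infinitely many iterates of this geodesic lie in the same class, and a critical point found by a minimax may be one of them. The same difficulty is met in the minimal period problem for Hamiltonian systems.

The basic open question is whether every Riemannian metric on $\RP^n$ has infinitely many non-contractible closed geodesics. In 1981, Ballmann, Thorbergsson and Ziller \cite{BTZ} studied classes of finite order for generic metrics. For bumpy Finsler metrics, Duan, Long and Xiao \cite{DLX} and Liu and Xiao \cite{LX} found two non-contractible closed geodesics on real projective spaces. Liu, Long and Xiao \cite{LLX} extended this to compact space forms; see also Taimanov \cite{Tai}. In 2023, Liu, Wang and Yan \cite{LWY} found infinitely many on every positively curved $\RP^2$.

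In 2026 the existence of infinitely many closed geodesics, with no condition on the homotopy class, was proved for spheres \cite{OAI}, for compact rank one symmetric spaces \cite{CDZ}, and for manifolds that are simply connected or have finite fundamental group \cite{SC,FG}. These statements do not answer the question above, since closed geodesics of the universal cover may all project to curves that are contractible when traversed once. The round lens spaces of Remark \ref{r:sharp} show that this really can happen, up to finitely many exceptions.

\subsection{Main results}
We assume the following.
\begin{enumerate}
\item[(M1)] $M$ is a closed connected Riemannian manifold of dimension $n\ge4$, and its universal cover $S$ is homotopy equivalent to $S^n$.
\item[(M2)] $h\in\Gamma=\pi_1(M)$ is nontrivial and is conjugate to $h^{-1}$.
\end{enumerate}
Then $S$ is compact and $\Gamma$ is finite. Two closed geodesics are \emph{geometrically distinct} if their images differ. Let $\cP_h$ be the set of images of closed geodesics in the free homotopy class $[h]$. For $c\in\cP_h$, let $\ell(c)$ be the length of the prime closed geodesic with image $c$.

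\begin{theorem}\label{t:main}
Suppose {\rm(M1)} and {\rm(M2)} hold. Then
\[\sum_{c\in\cP_h}\frac1{\ell(c)}=\infty .\]
In particular, the class $[h]$ contains infinitely many geometrically distinct closed geodesics.
\end{theorem}

\begin{corollary}\label{c:RP}
Every Riemannian metric on $\RP^n$, $n\ge4$, has infinitely many geometrically distinct non-contractible prime closed geodesics. If $\cN(T)$ is the number of those of length at most $T$, then for every $\delta>0$,
\[\limsup_{T\to\infty}\frac{\cN(T)(\log T)^{1+\delta}}{T}=\infty .\]
\end{corollary}

\begin{corollary}\label{c:even}
If $M$ satisfies {\rm(M1)} and $\pi_1(M)$ has even order, then $M$ has infinitely many geometrically distinct non-contractible closed geodesics.
\end{corollary}

\begin{remark}\label{r:sharp}
(a) Condition (M2) cannot be dropped. Let $q$ be an odd prime and $h=\mathrm{diag}(e^{2\pi i a_1/q},\dots,e^{2\pi i a_m/q})$, where the $2m$ numbers $\pm a_j$ are distinct modulo $q$. The only real $2$-planes invariant under a nontrivial power of $h$ are the coordinate planes. So the round lens space $S^{2m-1}/\langle h\rangle$ has exactly $m$ geometrically distinct non-contractible closed geodesics.

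(b) Our proof does not cover $n=2,3$. Its last step needs the loop space to have no cohomology one degree below its even classes, and this fails in those two dimensions.
\end{remark}

\subsection{Methods and new observations}
A related use of time shifts appears in Zhou's work \cite{Zh} on minimal periods in reversible Hamiltonian systems, which develops an argument of Ekeland and Hofer \cite{EH}. There the index iteration inequalities leave open that a mountain-pass solution is a double iterate. This is excluded by letting the half-period shift act on a sublevel set of the action: the shift would exchange two distinct path components while fixing a point of one of them. Thus an iterate that the indices permit can still be ruled out by the action of the time shift on the sublevel sets.

We study the effect of a time shift on all the cohomology of the sublevel sets, not only on their path components. The half-period shift has no fixed point among non-contractible loops on $\RP^n$, so we shift by $1/p$ of the period, for a large prime $p$. This shows that the number $\kappa(t)$ of independent even classes of the sublevel set at level $t$ that do not extend to the whole loop space satisfies $\kappa(t)\ge\kappa(t/p)$. If there are too few geodesics, then $\kappa$ is bounded, so equality holds on long intervals. On such intervals reversibility keeps the sum of the Betti numbers in degrees $2j$ and $2j-1$ constant modulo $2$. The topology of the loop space does not allow this.

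Several tools come from elsewhere. Equivariant localization on sublevel sets and loop reversal are used in the recent works \cite{OAI,CDZ,SC,FG}, and uniform filling estimates are obtained by a cutting homotopy in \cite{SC}. We claim no priority for these tools. No result of those papers is used; the versions needed for non-contractible loops are proved below. Combining a Smith inequality with a uniform bound follows Shelukhin \cite{Sh} and \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. The cutting operation is that of Goresky and Hingston \cite{GH}. Lemma \ref{l:cut} is modelled on the associativity of the product in \cite{CHO}, and is related to the resonance theorem of \cite{HR}.

Section \ref{s:sub} contains the monotonicity inequality and the parity theorem, and Section \ref{s:fill} the filling estimate. The main results are proved in Section \ref{s:proof}. Two lemmas of a more standard nature are proved in the appendix.

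\section{Study of the sublevel sets}\label{s:sub}
\subsection{The variational framework}
We regard $\Gamma$ as a group of isometries acting freely on $S$. Let $q\ge2$ be the order of $h$, and set
\[\Lambda=\{\gamma\in H^1_{\rm loc}(\R,S);\ \gamma(s+1)=h\gamma(s)\},\qquad E(\gamma)=\int_0^1|\dot\gamma|^2\,ds,\qquad \Lambda^t=\{E<t^2\}.\]
The circle $\T=\R/q\Z$ acts on $\Lambda$ by time shifts. The critical points of $E$ are the lifts of closed geodesics in $[h]$, and we call their $\T$-orbits \emph{critical circles}. Let $\Sigma$ be the set of critical values of $\sqrt E$. A number $t>0$ is \emph{regular} if $t\notin\Sigma$. Every element of $\Sigma$ is a multiple of some $\ell(c)$, $c\in\cP_h$, and at most $2|\Gamma|$ critical circles correspond to a given $c$ and a given multiple.

Throughout, $p$ is a prime with $p\equiv1\pmod{2q}$. Unless stated otherwise, coefficients are in $\F=\Z/p\Z$. We write $H^*(B\T)=\F[u]$, $\deg u=2$, and
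\[N_t=H^*_\T(\Lambda^t),\qquad b_j(t)=\dim H^j(\Lambda^t).\]
Superscripts $\ev$ and $\odd$ denote the even and odd parts. We use three standard facts.
\begin{enumerate}
\item[(F1)] $E$ satisfies the Palais--Smale condition. For regular $t$, the space $\Lambda^t$ is homotopy equivalent to a compact manifold with boundary that consists of broken geodesics, equivariantly for any given finite subgroup of $\T$ (cf.\ \cite[\S16]{Mi}). Hence $H^*(\Lambda^t)$ is finite-dimensional and $N_t$ is a finitely generated $\F[u]$-module.
\item[(F2)] Let $a<b$ be regular. If $[a,b]$ contains a single critical value $t$, with finitely many critical circles $O$, then
\[H^*_\T(\Lambda^b,\Lambda^a)=\bigoplus_O H^*_\T(\Lambda^t\cup O,\Lambda^t),\]
and likewise without $\T$ (cf.\ \cite{GM2,Hi}).
\item[(F3)] Suppose all critical circles are isolated, and fix $c\in\cP_h$. Then $\dim H_*(\Lambda^t\cup O,\Lambda^t)$ is bounded, independently of $p$, as $O$ ranges over the critical circles lying over $c$ and $t$ is the level of $O$. Indeed, by Gromoll and Meyer \cite{GM1,GM2}, the local homology transverse to $O$ is a degree shift of that of one of finitely many isolated critical points on finite-dimensional manifolds. These have finitely generated integral local homology.
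\end{enumerate}

Set $\nu=n-1$ for odd $n$, and $\nu=2(n-1)$ for even $n$. Then $\nu$ is even and $\nu\ge4$. The next lemma is proved in Appendix \ref{a:top}.

\begin{lemma}\label{l:top}
The space $H^j(\Lambda)$ is one-dimensional for $j=k\nu$, $k\ge0$, and for $j=k\nu+1$, $k\ge1$. It vanishes for all other $j$. The map $H^{\ev}_\T(\Lambda)\to H^{\ev}(\Lambda)$ is onto.
\end{lemma}

\subsection{The shift by a fraction of the period}
Let $C_p\subset\T$ be generated by the shift by $q/p$. Since $h^p=h$, the iteration $\gamma\mapsto\gamma(p\,\cdot)$ maps $\Lambda$ into the fixed set of $C_p$. It maps onto this set, because $\gamma(s+q/p)=\gamma(s)$ implies
\[\gamma(s+\tfrac1p)=\gamma\big(s+1-\tfrac{p-1}{q}\cdot\tfrac qp\big)=h\gamma(s).\]
Thus $(\Lambda^t)^{C_p}\cong\Lambda^{t/p}$. Also $p\Sigma\subset\Sigma$, so $t/p$ is regular whenever $t$ is.

\begin{lemma}\label{l:loc}
For $0<t\le\infty$ there are degree-preserving $\F[u]$-linear maps
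\[\rho_t\colon H^*_\T(\Lambda^t)\to H^*(\Lambda^{t/p})[u]\]
that commute with restrictions. For finite regular $t$, the map $\rho_t$ becomes an isomorphism after inverting $u$.
\end{lemma}
\begin{proof}
Write $H^*(BC_p)=\F[u,\theta]/(\theta^2)$ with $\deg\theta=1$. For a $\T$-space $Y$, the Borel construction for $C_p$ is a circle bundle over the one for $\T$, and $\theta$ restricts to a generator on the fibre. By the Leray--Hirsch theorem, $H^*_\T(Y)=H^*_{C_p}(Y)/\theta H^*_{C_p}(Y)$, naturally in $Y$. If $C_p$ acts trivially, this quotient is $H^*(Y)[u]$.

Let $\rho_t$ be the restriction to the fixed set, taken modulo $\theta$. The localization theorem \cite[Chapter III]{Hs} states that, for a finite $C_p$-complex, restriction to the fixed set is an isomorphism on $H^*_{C_p}$ after inverting $u$. It applies by (F1).
\end{proof}

For regular $t$, define
\[\kappa(t)=\dim\coker\big(H^{\ev}(\Lambda)\to H^{\ev}(\Lambda^t)\big).\]
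This function is constant on intervals disjoint from $\Sigma$.

\begin{proposition}\label{p:mono}
For regular $t$,
\[\kappa(t)\ge\kappa(t/p)+\dim\ker(u|_{N_t^{\odd}}).\]
In particular, if $\kappa(t)=\kappa(t/p)$, then $N_t^{\odd}$ has no $u$-torsion.
\end{proposition}
\begin{proof}
The Gysin sequence gives
\[0\to N_t^{\ev}/uN_t^{\ev}\to H^{\ev}(\Lambda^t)\to\ker(u|_{N_t^{\odd}})\to0 .\]
Let $G\subset N_t^{\ev}$ be the image of $H^{\ev}_\T(\Lambda)$, and let $Q=N_t^{\ev}/G$. By Lemma \ref{l:top}, $G$ and $H^{\ev}(\Lambda)$ have the same image in $H^{\ev}(\Lambda^t)$. Hence
\[\kappa(t)=\dim Q/uQ+\dim\ker(u|_{N_t^{\odd}}).\]

Let $I$ be the image of $H^{\ev}(\Lambda)$ in $H^{\ev}(\Lambda^{t/p})$. By Lemma \ref{l:loc}, $\rho_t(G)\subset I[u]$, and $Q[u^{-1}]$ maps onto $\big(H^{\ev}(\Lambda^{t/p})/I\big)[u,u^{-1}]$. So $Q$ has rank at least $\kappa(t/p)$. Since $Q$ is finitely generated, $\dim Q/uQ$ is at least its rank.
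\end{proof}

\subsection{Time reversal and the parity theorem}
\begin{lemma}\label{l:rev}
In the situation of {\rm(F2)}, $\dim H^j_\T(\Lambda^b,\Lambda^a)$ is even for every $j$.
\end{lemma}
\begin{proof}
By (M2) there is $g\in\Gamma$ with $ghg^{-1}=h^{-1}$. After replacing $g$ by an odd power, its order is a power of $2$. The formula $(\sigma\gamma)(s)=g^{-1}\gamma(-s)$ defines a map $\sigma\colon\Lambda\to\Lambda$ whose order is a power of $2$. It preserves $E$ and reverses the $\T$-action. So it permutes the critical circles, and the summands of $O$ and $\sigma O$ in (F2) have the same dimension in each degree.

Suppose $\sigma O=O$. Then $g^{-1}\gamma(-s)=\gamma(s+s_0)$ for some $\gamma\in O$ and $s_0\in\R$. Taking $s=-s_0/2$ shows that $g$ has a fixed point, so $g=1$. Differentiating then gives $\dot\gamma(s_0/2)=0$, which is impossible for a non-constant geodesic. Hence every $\sigma$-orbit of critical circles has even cardinality.
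\end{proof}

\begin{theorem}[The Parity Theorem]\label{t:parity}
Let $a<b$ be regular. Assume that
\begin{enumerate}[\rm(i)]
\item $\Lambda^b$ contains only finitely many critical circles;
\item $[a/p,b/p]\cap\Sigma=\emptyset$;
\item $\kappa(t)=\kappa(t/p)$ for all regular $t\in[a,b]$.
\end{enumerate}
Then for every even $j$,
\[b_j(a)+b_{j-1}(a)\equiv b_j(b)+b_{j-1}(b)\pmod 2 .\]
\end{theorem}
\begin{proof}
By subdividing, we may assume that $[a,b]$ contains exactly one critical value. By (iii) and Proposition \ref{p:mono}, $u$ is injective on $N_a^{\odd}$ and on $N_b^{\odd}$. For even $j$, put
\[d_j(t)=\dim N_t^j-\dim N_t^{j-1}.\]
For $t=a,b$, the Gysin sequence contains the exact sequence
\[0\to N_t^{j-3}\to N_t^{j-1}\to H^{j-1}(\Lambda^t)\to N_t^{j-2}\to N_t^j\to H^j(\Lambda^t)\to0 .\]
Therefore
\begin{equation}\label{e:gysin}
b_j(t)-b_{j-1}(t)=d_j(t)-d_{j-2}(t).
\end{equation}

Let $L=H^*_\T(\Lambda^b,\Lambda^a)$. By (ii) and Lemma \ref{l:loc}, the restriction $N_b\to N_a$ is an isomorphism after inverting $u$. So $L$ is a torsion module, and $L^{\odd}\to N_b^{\odd}$ is zero. The sequence of the pair thus breaks into exact pieces
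\[0\to N_b^{j-1}\to N_a^{j-1}\to L^j\to N_b^j\to N_a^j\to L^{j+1}\to0 .\]
They give $d_j(b)-d_j(a)=\dim L^j-\dim L^{j+1}$, which is even by Lemma \ref{l:rev}. The theorem follows from \eqref{e:gysin}.
\end{proof}

\section{Filling estimates in path spaces: old and new}\label{s:fill}
In this section $C$ denotes constants that depend only on $S$ and $h$. They may grow from line to line, but \emph{they do not depend on $p$, on the degree or on the level.}

\subsection{Bounded level and bounded degree}
Let $P_{xy}$ be the space of $H^1$ paths in $S$ from $x$ to $y$, and let $P^t_{xy}$ be the subspace of paths of length less than $t$. The inclusion of the energy sublevel $\{E<t^2\}$ into the length sublevel is a weak homotopy equivalence. This is proved by reparametrization in \cite[\S2]{GH}, and the proof is the same for $P_{xy}$ and for $\Lambda$. So in this section we use length sublevels, also for $\Lambda$.

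Concatenation is denoted by a dot, and it adds levels. Concatenating with minimal geodesics changes the endpoints and raises the level by at most $C$. Doing this and then undoing it is homotopic to the inclusion, after another increase by $C$. So the estimates below do not depend on the endpoints, which we sometimes omit.

By the Bott--Samelson theorem, the Pontryagin ring is $H_*(P_{xx})=\F[v]$ with $\deg v=n-1$. We also write $v^k$ for the corresponding class of $H_*(P_{xy})$. A class of $H_*(P^t)$ is called \emph{inessential} if it vanishes in $H_*(P)$, and we say that it \emph{dies by level} $t'$ if it vanishes in $H_*(P^{t'})$. We use the same words for $\Lambda$ and its subspaces.

The following lemma is essentially due to Nabutovsky and Rotman \cite{NR}. A proof is given in Appendix \ref{a:fill}.

\begin{lemma}\label{l:old}
\begin{enumerate}[\rm(i)]
\item For every $t$ there is $t'$, independent of $p$, such that every inessential class of $H_*(P^t)$ dies by level $t'$.
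\item For every $d$ there is $C_d$, independent of $p$ and $t$, such that every inessential class of $H_*(P^t)$ of degree at most $d$ dies by level $t+C_d$.
\end{enumerate}
\end{lemma}

\subsection{A cutting identity}
Fix three distinct points $x_0,x_1,x_2$ and a minimal geodesic $\alpha$ from $x_0$ to $x_1$. Fix $\varepsilon\in(0,1)$ smaller than their mutual distances and than the injectivity radius. Write $\Omega=P_{x_1x_1}$, and set
\[c_k=\inf\{t;\ v^k\text{ lies in the image of }H_*(\Omega^t)\}.\]
Then $c_k>0$ for $k\ge1$, and $c_{k+1}\le c_k+c_1$. Since $v$ is represented by a fixed map $S^{n-1}\to\Omega$, we have $c_1\le C$.

\begin{lemma}\label{l:cut}
Let $k\ge1$ and $t_0=c_k+c_1+\diam S+1$. Let $z\in H_*(P^{t_0}_{x_0x_1})$ represent $v^{k+1}$.
\begin{enumerate}[\rm(i)]
\item We have $c_k\le c_{k+1}+C$.
\item Let $y\in H_j(P^t_{x_1x_2})$ with $j>k(n-1)$ and $t\ge c_k$. Then there is a class $y'\in H_{j-(k+1)(n-1)}(P^{t-c_k+3}_{x_1x_2})$ such that
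\[\alpha\cdot y=z\cdot y'\quad\text{in }H_j(P^{t+C}_{x_0x_2}).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $m=k(n-1)$ and $c=c_k$. The class of $H^m(\Omega)$ dual to $v^k$ vanishes on $\Omega^c$. So it lifts to a class $\tau\in H^m(\Omega,\Omega^c)$.

\emph{Step 1: the cutting operation.} Consider
\[W=P^{t_0}_{x_0x_1}\times P^t_{x_1x_2}\times[0,1]^2,\]
with points $(\zeta,\eta,r,s)$. On the open set $U=\{d(\zeta(r),\eta(s))<\varepsilon\}$, let $\beta$ be the short geodesic from $\zeta(r)$ to $\eta(s)$ and $\bar\beta$ its reverse. Define
\[\phi=\zeta|_{[0,r]}\cdot\beta\cdot\eta|_{[s,1]}\in P_{x_0x_2},\qquad \psi=\eta|_{[0,s]}\cdot\bar\beta\cdot\zeta|_{[r,1]}\in\Omega .\]
Their lengths satisfy $\ell(\phi)+\ell(\psi)<t_0+t+2\varepsilon$. Set
\[D_0=\{\zeta(r)=\eta(s)\},\qquad D=D_0\cap\{\ell(\psi)\ge c\},\qquad V=U\cap\{\ell(\psi)>c-\varepsilon\}.\]
Then $D$ is closed, $V$ is an open neighbourhood of $D$, and $\phi$ maps $V$ into $P^{t_1}_{x_0x_2}$, where $t_1=t_0+t-c+3\varepsilon$. Let $\mu\in H^n(U,U\setminus D_0)$ be the pullback of the Thom class of the diagonal of $S\times S$. The class $\mu\cup\psi^*\tau$ lies in $H^{n+m}(U,U\setminus D)$. Excision to $V$, cap product with this class, and $\phi_*$ define a map
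\[\Theta\colon H_i(W,W\setminus D)\to H_{i-n-m}(P^{t_1}_{x_0x_2}).\]

The set $D$ misses the four corners of the square. At $(r,s)=(1,0)$ the loop $\psi$ is constant, and at the other corners $\zeta(r)\ne\eta(s)$. So each edge $e$ gives a class $\Theta(z\times y\times e)$. These four classes add up to zero, because $z\times y\times\partial[0,1]^2$ is a boundary in $W$.

\emph{Step 2: the four edges.} On the edge $s=0$, the loop $\psi$ and the sets $D,V$ do not depend on $\eta$, and $\phi$ ends with the whole path $\eta$. So this edge contributes $z'\cdot y$ for a class
\[z'\in H_0(P^{t_0-c+3}_{x_0x_1}),\]
obtained by applying the operation to $z\times[0,1]$. The degree is zero because $\deg z+1=n+m$. In the same way, the edge $r=1$ contributes $z\cdot y''$ for a class $y''\in H_{j-(k+1)(n-1)}(P^{t-c+3}_{x_1x_2})$.

On the edge $r=0$, even $D_0$ misses both endpoints. Moreover $\ell(\phi)<t+\varepsilon\le t_1$ on all of $U$ along this edge. By naturality of the cap product, its contribution can therefore be computed with $U$, $D_0$ and the image of $\tau$ in $H^m(\Omega)$. Here $U$, $\mu$ and $\phi$ do not depend on $\zeta$. So the contribution has the form $\phi_*\big((\psi^*\tau/z)\cap w\big)$, where $/$ is the slant product. It vanishes because $\deg z>m$. On the edge $s=1$ we have $\ell(\phi)<t_0+\varepsilon\le t_1$, since $t\ge c$. That edge contributes zero for the same reason, because $\deg y>m$. Hence
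\begin{equation}\label{e:cut}
z'\cdot y+z\cdot y''=0\quad\text{in }H_j(P^{t+C}_{x_0x_2}).
\end{equation}

\emph{Step 3: the image of $z'$ in $H_0(P_{x_0x_1})=\F$ is nonzero.} The operation $z\mapsto z'$ is also defined without a length bound on $\zeta$. So this image depends only on the class $v^{k+1}\in H_*(P_{x_0x_1})$. Represent that class as $f\cdot w$. Here $w$ represents $v^k\in H_m(P_{x_2x_1})$, and $f\colon S^{n-1}\to P_{x_0x_2}$ is a smooth family whose adjoint map from the suspension of $S^{n-1}$ to $S$ has degree one and has $x_1$ as a regular value.

Split the interval of $r$ at the junction of the two paths, where $\zeta(r)=x_2\ne x_1$. On the first part, the family $f$ passes through $x_1$ finitely many times, with signs adding up to $\pm1$. At each passage, $\psi$ is $w$ preceded by a fixed path. So the first part contributes $\pm\langle\tau,v^k\rangle=\pm1$. On the second part, $\psi$, $D$ and $V$ do not depend on $f$. The contribution is then the product of $f$ with a class of degree $m+1-(n+m)<0$, so it is zero.

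\emph{Step 4: conclusion.} If $c_{k+1}+\diam S<c_k$, then $v^{k+1}$ is represented in $P_{x_0x_1}$ by paths shorter than $c$. For such paths $D$ misses the edge $s=0$, which contradicts Step 3. This proves (i).

The class $z'$ lies at a level at most $C$. By Step 3 and Lemma \ref{l:old}(i), it equals $\pm[\alpha]$ after the level is raised by $C$. Now \eqref{e:cut} gives (ii), with $y'=\mp y''$.
\end{proof}

\subsection{Uniform filling}
\begin{proposition}\label{p:based}
Every inessential class of $H_*(P^t)$ dies by level $t+C$.
\end{proposition}
\begin{proof}
Let $y\in H_j(P^t_{x_1x_2})$ be inessential. If $j\le n-1$ or $t<c_1$, apply Lemma \ref{l:old}. Otherwise let $k\ge1$ be the largest integer with $k(n-1)<j$ and $c_k\le t$, and take $z,y'$ from Lemma \ref{l:cut}. Multiplication by $v^{k+1}$ is injective on $\F[v]$, so $y'$ is inessential.

By the choice of $k$, either $j\le(k+1)(n-1)$ or $c_{k+1}>t$. In the first case $\deg y'\le0$. In the second case $t-c_k<c_1$, so $y'$ lies at a level at most $C$. In both cases Lemma \ref{l:old} shows that $y'$ dies by level $t-c_k+C$. Then $z\cdot y'$ dies by level $t+C$, and hence so do $\alpha\cdot y$ and $y$.
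\end{proof}

For $k\ge0$, let $s_k$ be the infimum of the $t$ for which $H_{k\nu}(\Lambda^t)\to H_{k\nu}(\Lambda)$ is nonzero.

\begin{proposition}\label{p:free}
There is $C\ge1$, independent of $p$, such that:
\begin{enumerate}[\rm(i)]
\item every inessential class of $H_*(\Lambda^t)$ dies by level $t+C$;
\item every open interval of length $C$ contained in $(C,\infty)$ contains some $s_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $U_1\subset S$ be a small open ball, and let $U_2$ be the complement of a smaller concentric closed ball. Both sets can be contracted along paths of bounded length. Let $\Lambda_1$, $\Lambda_2$, $\Lambda_{12}$ be the subsets of $\Lambda$ on which $\gamma(0)$ lies in $U_1$, $U_2$, $U_1\cap U_2$ respectively. Add the contracting path at the start of $\gamma|_{[0,1]}$ and its $h$-image at the end. This identifies $\Lambda_1^t$, $\Lambda_2^t$ with $P^t$, and $\Lambda_{12}^t$ with $S^{n-1}\times P^t$, up to homotopy and shifts of the level by $C$. So (i) holds for these three spaces by Proposition \ref{p:based}. Consider the Mayer--Vietoris sequence
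\[H_j(\Lambda_{12}^t)\xrightarrow{\ \iota\ }H_j(\Lambda^t_1)\oplus H_j(\Lambda^t_2)\to H_j(\Lambda^t)\xrightarrow{\ \partial\ }H_{j-1}(\Lambda^t_{12}).\]

(i) Let $\xi\in H_j(\Lambda^t)$ be inessential. Then $\partial\xi$ is inessential, so at level $t+C$ the class $\xi$ is the image of some $\xi_1$ in the direct sum. If $\xi_1$ is inessential, we are done. Otherwise $j=k(n-1)$ for some $k$ with $c_k\le t+C$, and $\xi_1=\iota\omega$ at level $\infty$ for some $\omega\in H_j(\Lambda_{12})$. This last group is spanned by $v^k$ and, if $k\ge1$, by $[S^{n-1}]\times v^{k-1}$. By Lemma \ref{l:cut}(i), $\omega$ is represented at level $t+C$. The class $\xi_1-\iota\omega$ is inessential, so it dies after a further increase by $C$. Its image is $\xi$.

(ii) Let $j=k\nu$ and $k'=k\nu/(n-1)$. Since $H_{j-1}(\Lambda_{12})=0$, the group $H_j(\Lambda)$ is generated by the image of $v^{k'}$. So $s_k\le c_{k'}+C$. For the same reason $\partial\xi$ is inessential for every $\xi\in H_j(\Lambda^t)$. Thus $\xi$ comes from the direct sum at level $t+C$, which gives $c_{k'}\le s_k+C$. It follows that $s_0\le C$ and $s_{k+1}\le s_k+C$. Finally $s_k\to\infty$ by (F1). After enlarging $C$, this proves (ii).
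\end{proof}

\section{Proof of the main theorems}\label{s:proof}
\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that $A=\sum_{c\in\cP_h}1/\ell(c)$ is finite. Let $\cN(T)$ be the number of $c\in\cP_h$ with $\ell(c)\le T$. For $T\ge T_0$ we have
\[\cN(T)-\cN(T_0)\le T\sum_{\ell(c)>T_0}\frac1{\ell(c)},\]
so $\cN(T)=o(T)$. Each sublevel contains only finitely many critical circles, and $\Sigma$ is discrete. For $\cP'\subset\cP_h$, the number of multiples of the lengths $\ell(c)$, $c\in\cP'$, that lie in an interval $[a,b]$ is at most
\begin{equation}\label{e:count}
(b-a)\sum_{c\in\cP'}\frac1{\ell(c)}+\cN(b).
\end{equation}

\emph{Step 1: choice of the constants.} Fix $C$ from Proposition \ref{p:free}. Choose a finite set $\cP_0\subset\cP_h$ with
\[\sum_{c\in\cP_h\setminus\cP_0}\frac1{\ell(c)}<\frac1{4C}.\]
Call a regular $t$ \emph{good} if $[t,t+C]$ contains no multiple of any $\ell(c)$ with $c\in\cP_h\setminus\cP_0$. Let $K_t\subset H_*(\Lambda^t)$ be the space of inessential classes. By duality, $\kappa(t)=\dim K_t^{\ev}$.

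By Proposition \ref{p:free}(i), $K_t$ is a quotient of $H_{*+1}(\Lambda^{t+C},\Lambda^t)$. If $t$ is good, this pair contains a bounded number of critical circles, all lying over $\cP_0$. By (F2) and (F3), there is an integer $B$, independent of $p$, with
\begin{equation}\label{e:B}
\dim K_t\le B\quad\text{for all good }t.
\end{equation}
Put $R=(2B+1)C$. By Dirichlet's theorem, fix a prime $p\equiv1\pmod{2q}$ with $p>4RA$.

\emph{Step 2: $\kappa$ is bounded.} Let $0<a_0<b_0$ with $[a_0,b_0]\cap\Sigma=\emptyset$, and put $J_i=[p^ia_0,p^ib_0]$. By \eqref{e:count}, as $i\to\infty$,
\begin{equation}\label{e:good}
\big|\{t\in J_i;\ t\text{ is not good}\}\big|\le\big(\tfrac14+o(1)\big)|J_i| ,
\end{equation}
where $|\cdot|$ is Lebesgue measure. So $J_i$ contains a good $t$ for large $i$. By Proposition \ref{p:mono} and \eqref{e:B},
\[\kappa(a_0)=\kappa(t/p^i)\le\kappa(t)\le B .\]
Every regular number can serve as $a_0$. Hence $\kappa\le B$.

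\emph{Step 3: an interval on which the Parity Theorem applies.} Now choose $[a_0,b_0]$ so that $\kappa$ takes its maximal value on it. By Proposition \ref{p:mono} and induction on $i$, $\kappa$ takes this value at all regular points of every $J_i$. So $\kappa(t)=\kappa(t/p)$ for regular $t\in J_i$, $i\ge1$.

Consider the points $a$ with $[a,a+R]\subset J_i$. By \eqref{e:good}, those for which $a$ or $a+R$ is not good form a set of measure at most $(\frac12+o(1))|J_i|$. By \eqref{e:count} applied to $J_{i-1}$, those for which $[a,a+R]$ meets $p\Sigma$ form a set of measure at most $(RA/p+o(1))|J_i|$. Since $RA/p<\frac14$, for large $i$ there is a point $a>C$ in neither set. Put $b=a+R$. Then $a$ and $b$ are good, and all hypotheses of Theorem \ref{t:parity} hold.

\emph{Step 4: the contradiction.} By Proposition \ref{p:free}(ii), we have $s_k\in(a,b)$ for at least $2B+1$ values of $k$. By \eqref{e:B}, $\dim K_a+\dim K_b\le2B$. So for one of these $k$, both $K_a$ and $K_b$ vanish in degrees $j=k\nu$ and $j-1$. Since $\nu\ge4$, Lemma \ref{l:top} gives $H_{j-1}(\Lambda)=0$ and $\dim H_j(\Lambda)=1$. As $a<s_k<b$, we obtain
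\[b_{j-1}(a)=b_j(a)=b_{j-1}(b)=0,\qquad b_j(b)=1 .\]
This contradicts Theorem \ref{t:parity}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:RP} and \ref{c:even}]
An element of order two satisfies (M2), and every group of even order contains one. This proves Corollary \ref{c:even}. On $\RP^n$, the set $\cP_h$ consists of the images of the non-contractible prime closed geodesics. If $\cN(T)=O\big(T/(\log T)^{1+\delta}\big)$, then partial summation shows that $\sum_{c\in\cP_h}1/\ell(c)$ converges. This contradicts Theorem \ref{t:main}.
\end{proof}

\appendix
\section{Appendix}
\subsection{The cohomology of the twisted loop space}\label{a:top}
\begin{proof}[Proof of Lemma \ref{l:top}]
The quotient of a homotopy sphere by a free cyclic action is homotopy equivalent to a lens space or a real projective space \cite[Chapter 14]{Wa}. An equivariant homotopy equivalence of the spheres induces a $\T$-equivariant map of the spaces $\Lambda$ that is a homotopy equivalence. So we may assume that $S$ is the round sphere and that $h$ is linear. Then $E$ is a Morse--Bott function. On fields $\xi$ normal to a great circle of length $l$, with $\xi(s+1)=h\xi(s)$, the index form is
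\[\int_0^1\big(|\dot\xi|^2-l^2|\xi|^2\big)\,ds .\]

If $q=2$, then $h=-1$. The critical manifolds are copies of the unit tangent bundle $T^1S^n$, at the lengths $(2k+1)\pi$, $k\ge0$. The negative space is spanned by the normal vectors multiplied by $\cos((2i+1)\pi s)$ and $\sin((2i+1)\pi s)$, $0\le i<k$. So the negative bundle is orientable of rank $2k(n-1)$.

If $q>2$, then $h$ has no real eigenvalue. Choose an orthogonal complex structure for which all its eigenvalues have positive imaginary part. The critical manifolds are the unit spheres of the complex eigenspaces. The index form is Hermitian, so the negative bundles are complex.

In both cases a critical manifold $Y$ is a circle bundle over a complex quadric or a complex projective space $X$. The integral cohomology of $X$ is free and lies in even degrees. The group $\T$ acts on $Y$ through a $w$-fold cover of the structure group, for some $w\ge1$. The Borel construction of $Y$ is therefore a circle bundle over $X\times B\T$ with Euler class $wu-e$, where $e\in H^2(X;\Z)$. This class is not a zero divisor, so $H^{\odd}_\T(Y;\Z)=0$. The indices are even and tend to infinity. By the Thom isomorphism,
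\begin{equation}\label{e:even}
H^{\odd}_\T(\Lambda;\Z)=0 .
\end{equation}

If $n$ is odd, then $h$ is homotopic to the identity, so $\Lambda$ is homotopy equivalent to the free loop space of $S^n$. Its integral cohomology is $\Z$ in the degrees $k(n-1)$ and $k(n-1)+n$, $k\ge0$, and zero otherwise \cite{Zi}. If $n$ is even, then $q=2$, and $H^*(T^1S^n;\Z[\frac12])$ is free of rank one in the degrees $0$ and $2n-1=\nu+1$. The $k$-th critical manifold contributes classes in the degrees $k\nu$ and $(k+1)\nu+1$. Since $\nu>2$, no class has degree one more than that of a class from a lower level. So there is no cancellation.

Thus $H^*(\Lambda;\Z[\frac12])$ is free, with the ranks stated in the lemma. Every class of $H^{\ev}(\Lambda;\F)$ lifts to it, and then to $H^{\ev}_\T(\Lambda;\Z[\frac12])$ by \eqref{e:even} and the Gysin sequence.
\end{proof}

\subsection{Filling in bounded level and bounded degree}\label{a:fill}
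\begin{proof}[Proof of Lemma \ref{l:old}]
The space $P$ is homotopy equivalent to a CW complex with one cell in each dimension $k(n-1)$. Every skeleton $Q$ of this complex is finite and injects in homology. Fix $t$ and $d$. After enlarging $t$, the space $P^t$ has the weak homotopy type of a finite complex. So its inclusion in $P$ is homotopic to a map that factors through a skeleton $Q$, which we take of dimension greater than $d+1$. By compactness, the image of $Q$ and the homotopy lie in some $P^{t'}$. This proves (i).

The map $\pi_i(P,P^t)\to\pi_i(P,P^{t'})$ factors through $\pi_i(P,Q)$, which is trivial for $i\le d+1$. So we also obtain:
\begin{enumerate}
\item[($*$)] every map $(D^i,\partial D^i)\to(P,P^t)$ with $i\le d+1$ is homotopic, relative to the boundary, to a map into $P^{t'}$.
\end{enumerate}

For (ii), let the class be carried by a map $f\colon K\to P^t_{xy}$, where $K$ is a finite complex of dimension at most $d$. Consider the map $K\times[0,1]\to S$, $(w,s)\mapsto f(w)(s)$. The initial segments $f(w)|_{[0,s]}$ form a lift of it to the fibration of paths starting at $x$. Triangulate $K\times[0,1]$ so finely that each simplex is mapped into a convex ball. Over such a ball the fibration is trivialized by appending short geodesics, which changes lengths by a bounded amount.

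Apply ($*$) skeleton by skeleton, keeping the constant paths over $K\times\{0\}$ fixed. After $d+2$ steps we obtain a lift $F(w,s)$ whose paths are shorter than a constant $C'$ depending only on $S$ and $d$. The family
\[F(w,s)\cdot f(w)|_{[s,1]},\qquad 0\le s\le1,\]
is a homotopy in $P^{t+C'}_{xy}$ from a reparametrization of $f$ to a map into $P^{C'}_{xy}$. Now apply (i) at the level $C'$.
\end{proof}

\end{document}
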